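\documentclass[12pt,a4paper]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\eqdf}{\triangleq}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\search}{\textsc{search}}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title{Three-Coloring Graphs of Degree Four and Large Girth\\
via Message Passing on Graph Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gr\"unbaum conjectured in 1970 that for every $k$ there are $k$-regular
$k$-chromatic graphs of arbitrarily large girth. The conjecture holds for
$k\le 3$, and has been known since 1978 to fail for $k\ge 5$. The case $k=4$
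remained open.

We settle this case. We prove that every graph of maximum degree $4$ and
sufficiently large girth is $3$-colorable, even in the sense of list coloring
and correspondence coloring. The same proof gives $4$ colors for maximum degree
$6$, and $5$ colors for maximum degree $9$.

The proof runs a message-passing algorithm on the universal cover, where it
makes no mistakes. We show that the color of a vertex can be recovered from $N$
adaptively chosen vertices with error smaller than any power of $1/N$. Error
$o(N^{-2})$ already suffices to color every graph of large girth.

The result extends to graphs whose short cycles are far apart. In particular, a
random lift of $K_5$ has chromatic number $3$ with probability tending to one.
This answers a question of Amit, Linial and Matou\v{s}ek.
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider vertex colorings of graphs of small degree that have no short
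cycles. The \emph{girth} of a graph is the length of its shortest cycle. By
Brooks' theorem, a triangle-free graph of maximum degree $k\ge3$ is
$k$-colorable. Gr\"unbaum~\cite{Gru70} conjectured that no assumption on the
girth improves this bound. Namely, he conjectured that for all $k$ and $g$ there
is a $k$-regular graph with chromatic number $k$ and girth at least $g$.

A $d$-regular graph of large girth agrees locally with its universal cover, the
infinite $d$-regular tree. It is therefore natural to color the tree by a
randomized local rule, and to apply the same rule to the graph. The difficulty
is that a rule of bounded range typically errs at a small fraction of the edges.
This loss is harmless if one looks for a large independent set. It cannot be
ignored if one looks for a proper coloring and has no spare color.

Our main result is that Gr\"unbaum's conjecture is false for $k=4$. To our
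knowledge, this was its only undecided case.

\paragraph{Previous Work.}
For $k=3$, the conjecture is witnessed by nonbipartite cubic graphs of large
girth. Borodin and Kostochka~\cite{BK77}, Catlin~\cite{Cat78} and
Lawrence~\cite{Law78} refuted it for $k\ge7$. Kostochka~\cite{Kos78} proved that
graphs of maximum degree $d$ and large girth are
$(\lfloor d/2\rfloor+2)$-colorable, which refutes it for $k\ge5$. For large $d$
the right order of magnitude is $d/\log d$~\cite{Kim95}. For $d=4$, none of these
results improves on Brooks' theorem. Graphs that are $4$-regular and
$4$-chromatic are known with girth $4$~\cite{Chv70} and with girth
$5$~\cite{Gru70}. See~\cite{JT95} for more background.

More is known about random graphs. Achlioptas and Molloy~\cite{AM97} and
Achlioptas and Moore~\cite{AM03} analyzed greedy algorithms that immediately
color every vertex that is left with one available color. They showed that these
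forced moves form a subcritical branching process. In this way it is proved
in~\cite{AM03} that a random $4$-regular graph is $3$-colorable with probability
bounded away from zero. Shi and Wormald~\cite{SW07a} raised this probability to
$1-o(1)$, and treated other small degrees in~\cite{SW07b}. Hoppen and
Wormald~\cite{HW18} transferred a wide class of greedy algorithms from random
regular graphs to all regular graphs of large girth. Their method controls the
sizes of the computed sets up to a small fraction of the vertices.

Amit, Linial and Matou\v{s}ek~\cite{ALM02} asked whether the chromatic number of
a random lift of $K_5$ is concentrated on a single value, which would be $3$ or
$4$. Farzad and Theis~\cite{FT12} proved $3$-colorability when one edge is
removed from $K_5$. Nir and P\'erez-Gim\'enez~\cite{NP21} determined the
chromatic number of random lifts of $K_{d+1}$ for roughly half of the values of
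$d$. For $K_5$ their result leaves both values possible.

\paragraph{Our Results.}
Our contributions are as follows.
(1)~We prove that graphs of maximum degree $4$ and large girth are $3$-colorable
(Corollary~\ref{coro:main}). Odd cycles show that three colors are needed.
(2)~We derive this from a general criterion, namely, the positivity of one
explicit polynomial (Theorem~\ref{thm:main}). The criterion also saves a color
over Kostochka's bound for degrees $6$, $8$ and $9$.
(3)~All the bounds hold for list coloring and for correspondence coloring.
(4)~We allow short cycles provided that they are far apart, and conclude that a
random lift of $K_5$ has chromatic number $3$ (Appendix~\ref{app:cycles}).
The girth required by the proof is a very large constant, and we do not
estimate it.

\paragraph{Techniques.}
Our proof resembles the way Even and Halabi~\cite{EH13} analyze the min-sum
algorithm. They pass to a graph cover in which message passing is a computation
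on a tree. There they compare the local computation with a global solution by
following a subtree along which the two disagree, and then they return to the
base graph. We too work on such a cover. Their global solution is a lifted optimum
of a linear program. Ours is a random fixed point of a message-passing rule on
the universal cover. The rule describes greedy coloring with forced moves, and
the idea of keeping these moves subcritical is taken from~\cite{AM97,AM03}. The
fixed point is a recursive tree process in the sense of Aldous and
Bandyopadhyay~\cite{AB05}.

We return to the base graph by the Lov\'asz Local Lemma. Applying the Local
Lemma to the failures of a randomized local algorithm is a known
idea~\cite{CP19,Ber23}. In its usual form it requires a failure probability that
is small compared with the inverse volume of a ball. Forced moves travel too far
for that. We observe that the volume of the ball can be replaced by the number
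of vertices that the algorithm actually reads, even though these vertices are
chosen adaptively (Proposition~\ref{prop:transfer}).

It remains to compute the fixed point while reading few vertices. We do so by
successive refinement. Each refinement follows chains of forced moves, and uses
the previous estimate only for the messages that enter a chain from the side.
Since the chains are subcritical, a refinement multiplies the cost by a constant.
An error survives $j$ refinements only through $j$ events that are ordered in
time. As in the analysis of greedy algorithms by Nguyen and Onak~\cite{NO08},
this gains a factor of $j!$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graph Terminology and Colorings}
Graphs are simple. They are finite, except for the infinite $d$-regular tree
$T_d$ and its subtrees. Throughout, $d\ge3$ and $q\ge3$ are fixed integers, and
$[q]\eqdf\{1,\dots,q\}$. For a nonnegative random variable $X$, let
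$\|X\|_r\eqdf(\E X^r)^{1/r}$.

\begin{definition}[correspondence coloring~\cite{DP18}]
A \emph{$q$-correspondence} on a graph $G$ consists of a set $L(v)$ of $q$ colors
for every vertex $v$, and a perfect matching between $L(u)$ and $L(v)$ for every
edge $uv$. Given a choice of one color from each $L(v)$, an edge is
\emph{violated} if the colors chosen at its ends are matched. The graph is
\emph{correspondence $q$-colorable} if every $q$-correspondence admits a choice
with no violated edge.
\end{definition}

Such a graph is $q$-choosable, and hence $q$-colorable. Indeed, given lists of
size $q$, match equal colors and complete each matching arbitrarily.

\subsection{The Local Lemma for Adaptive Tests}
Suppose that the vertices of a graph carry independent random labels. We use the
following standard form of the Local Lemma~\cite{EL75}. Consider finitely many
events $A_i$, where $A_i$ is determined by the labels in a nonempty set $U_i$. If
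$\sum_{j:\,U_j\cap U_i\ne\emptyset}\Pr[A_j]\le 1/4$ for every $i$, then with
positive probability no $A_i$ occurs. (Use the weights $2\Pr[A_i]$
in~\cite[Lemma~5.1.1]{AS16}.)

A \emph{test of size $s$} is a pair $(Q,F)$, where $Q$ is a random nonempty set
of at most $s$ vertices and $F$ is an event, called \emph{failure}. We require
that for every set $U$, the event $F\cap\{Q=U\}$ be determined by the labels in
$U$. The \emph{load} of a vertex $z$ with respect to a finite family of tests is
$\sum_{(Q,F)}\Pr[F\text{ and }z\in Q]$.

\begin{lemma}\label{lemma:tests}
If all tests have size $s$ and every load is at most $1/(4s)$, then with positive
probability no test fails.
\end{lemma}
\begin{proof}
Apply the Local Lemma to the events $F\cap\{Q=U\}$, over all tests and all sets
$U$ with $1\le|U|\le s$. The total probability of the events whose set meets a
given $U$ is at most the sum of the loads of the vertices of $U$. This sum is at
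most $1/4$.
\end{proof}

\section{A Message-Passing Algorithm for Coloring}\label{sec:alg}
In this section we define the algorithm and the condition under which it
succeeds. We then state the main results.

\subsection{The Update Rule}
The rule is motivated by the following process. Every vertex has a random
wake-up time and a random order of preference on the colors. An uncolored vertex
takes its favorite available color when it wakes up, or earlier if only one color
remains available. The message from $u$ to $v$ reports when and how $u$ would be
colored if $v$ stayed uncolored. The proofs use only the definitions below.

A \emph{message} is a pair $(\tau,c)\in(0,1)\times[q]$, consisting of a time and
a color. We also allow a \emph{blank} message, whose time is $\infty$. A
\emph{uniform} message is uniformly distributed on $(0,1)\times[q]$. A list of
messages \emph{shows} a color $c$ \emph{by time $t$} if it contains a message
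$(\tau,c)$ with $\tau\le t$. A \emph{label} is a pair $\omega=(\theta,\sigma)$,
where $\theta\in(0,1)$ and $\sigma$ is an ordering of $[q]$.

\begin{definition}[update rule]\label{def:rule}
Given a label $\omega=(\theta,\sigma)$ and a finite list $\mathbf m$ of messages,
the message $\Psi(\omega;\mathbf m)=(\tau,c)$ is defined as follows.
\begin{enumerate}
\item The \emph{forcing time} $\varphi$ is the first time by which $\mathbf m$
shows at least $q-1$ colors. If there is no such time, then $\varphi=\infty$.
\item $\tau\eqdf\min\{\theta,\varphi\}$.
\item $c$ is the first color in $\sigma$ that $\mathbf m$ does not show by time
$\tau$.
\end{enumerate}
Such a color exists if the finite times in $\mathbf m$ are distinct. If it does
not exist, let $c$ be the first color in $\sigma$.
\end{definition}

Let $p_j$ denote the probability that $j$ independent uniform colors take at most
$q-2$ distinct values. The probability that the forcing time of $d-1$ independent
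uniform messages exceeds $t\in[0,1]$ is
\[
D(t)\eqdf\sum_{j=0}^{d-1}\binom{d-1}{j}\,p_j\,t^j(1-t)^{d-1-j}.
\]
Note that $D(0)=1$ and $D(t)\ge p_{d-1}>0$.

\begin{definition}
The pair $(d,q)$ is \emph{subcritical} if $D(t)+(1-t)D'(t)>0$ for every
$t\in[0,1]$.
\end{definition}

\begin{claim}\label{claim:pairs}
The pairs $(4,3)$, $(6,4)$ and $(9,5)$ are subcritical.
\end{claim}
\begin{proof}
Let $x\eqdf1-t$. Differentiation gives
\[
D(t)+xD'(t)=\sum_{j=0}^{d-1}\binom{d-1}{j}\beta_j\,t^jx^{d-1-j},
\qquad \beta_j\eqdf p_j-(d-1-j)(p_j-p_{j+1}).
\]
For $(4,3)$ we have $(p_0,\dots,p_3)=(1,1,\frac13,\frac19)$, and the sum equals
\[
x^3-x^2t+\frac{xt^2}{3}+\frac{t^3}{9}
=x\Big(x-\frac t2\Big)^2+\frac{xt^2}{12}+\frac{t^3}{9}>0.
\]
For $(6,4)$ we have
$(p_0,\dots,p_5)=(1,1,1,\frac58,\frac{11}{32},\frac{23}{128})$ and
$(\beta_0,\dots,\beta_5)=(1,1,-\frac18,\frac1{16},\frac{23}{128},\frac{23}{128})$.
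The terms $j=1,2,3$ add up to $\frac58x^2t\,(8x^2-2xt+t^2)\ge0$.

For $(9,5)$ we have $p_0=\dots=p_3=1$ and
$(p_4,\dots,p_7)=(0.808,\,0.5776,\,0.3856,\,0.24736)$, where the decimals are
exact. Hence
\[
(\beta_0,\dots,\beta_8)=(1,\ 1,\ 1,\ 0.04,\ -0.1136,\ 0.0016,\ 0.10912,\ p_8,\ p_8).
\]
The terms $j=2,4,6$ add up to at least $x^2t^2(28x^4-8x^2t^2+3t^4)\ge0$.

In the last two cases the remaining terms are nonnegative, and the terms $j=0$
and $j=d-1$ do not vanish together.
\end{proof}

From now on we assume that $(d,q)$ is subcritical. Define
\begin{equation}\label{eq:a}
a(t)\eqdf\frac{1-t}{D(t)},\qquad\text{so that}\qquad
a'(t)=-\frac{D(t)+(1-t)D'(t)}{D(t)^2}<0 .
\end{equation}
The function $a$ decreases from $a(0)=1$ to $a(1)=0$. Every vertex $v$ receives
an independent label $\omega_v=(\theta_v,\sigma_v)$, where
$\Pr[\theta_v>t]=a(t)$, and $\sigma_v$ is uniform and independent of $\theta_v$.
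The density $-a'$ of $\theta_v$ is bounded by a constant $f_{\max}$.

We measure an algorithm by the number of labels that it reads, as in the volume
model of~\cite{RS20}.

\begin{definition}[probe algorithm]\label{def:probe}
An \emph{$N$-probe algorithm}, started at a vertex $v$ of $T_d$, first reads
$\omega_v$. In each further step it chooses, as a measurable function of what it
has read, some neighbors of the vertices already read, and reads their labels. It
reads at most $N$ vertices in total, and outputs a color. We require that, almost
surely, the set that it reads and its output commute with the automorphisms of
$T_d$ and with the permutations of $[q]$. Its \emph{conflict probability} is the
probability that two given adjacent vertices output the same color.
\end{definition}

\subsection{Main Results}\label{subsec:main}
The following two theorems are proved in Section~\ref{subsec:final}.

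\begin{theorem}[few probes]\label{thm:probe}
Let $(d,q)$ be subcritical. For every integer $k\ge1$ and every sufficiently
large $N$, there is an $N$-probe algorithm with conflict probability at most
$2N^{-k}$.
\end{theorem}

\begin{theorem}[large girth]\label{thm:main}
Let $(d,q)$ be subcritical. There is a constant $g$ such that every graph of
maximum degree at most $d$ and girth at least $g$ is correspondence
$q$-colorable.
\end{theorem}

Together with Claim~\ref{claim:pairs}, this gives the following corollary.

\begin{corollary}\label{coro:main}
There is a constant $g$ such that every graph of girth at least $g$ and maximum
degree at most $4$, $6$ or $9$ is, respectively, $3$-choosable, $4$-choosable or
$5$-choosable. In particular, no $4$-regular $4$-chromatic graph has girth at
least $g$.
\end{corollary}

Graphs with a few short cycles, and random lifts, are treated in
Appendix~\ref{app:cycles}.

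\section{Graph Liftings}\label{sec:lifts}
In this section we reduce the coloring of graphs of large girth to the design of
a probe algorithm on the universal cover.

\subsection{Completion to a Regular Graph}
An \emph{$M$-lift} of a graph is obtained by replacing every vertex by $M$
copies, and every edge by a perfect matching between the copies of its ends.
Every graph has finite lifts of arbitrarily large girth (see,
e.g.,~\cite[Section~4.2]{EH13}). The following consequence is standard.

\begin{proposition}\label{prop:regular}
A graph $G$ of maximum degree at most $d$ and girth at least $g$ is an induced
subgraph of a $d$-regular graph $H$ of girth at least $g$. Moreover, every path
of length less than $g$ in $H$ with both ends in $G$ is contained in $G$.
\end{proposition}
\begin{proof}
Give each vertex $v$ of $G$ exactly $d-\deg_G(v)$ \emph{slots}, and let $R$ be
the total number of slots. We may assume that $R>0$. Color the edges of $K_{R,R}$
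properly by the slots. Let $J$ be a lift of $K_{R,R}$ of girth at least $g$, with
the inherited edge coloring. Take one copy of $G$ for every vertex of $J$. For
every edge $xy$ of $J$ whose color is a slot of $v$, join the copies of $v$ at
$x$ and at $y$. The resulting graph $H$ is $d$-regular.

Consider a cycle of $H$, or a path with both ends in one copy of $G$. If it uses
a new edge, then its new edges form a nonempty closed trail in $J$. Hence there
are at least $g$ of them.
\end{proof}

\subsection{From the Universal Cover to the Base Graph}
Let $H$ be a $d$-regular graph of girth at least $4N$ with a $q$-correspondence.
Give its vertices independent labels, where $\sigma_v$ is now an ordering of
$L(v)$. Every ball of radius $2N-1$ in $H$ induces a tree, and is isomorphic to a
ball of $T_d$. On this tree, the sets $L(v)$ can be identified with $[q]$ so that
every matching becomes the identity.

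An $N$-probe algorithm reads only vertices within distance $N-1$ of its start.
We may therefore run it from every vertex $v$ of $H$, and obtain a set $Q_v$ of
vertices read and a color in $L(v)$. By the symmetry in
Definition~\ref{def:probe}, these almost surely do not depend on the
identifications.

\begin{proposition}\label{prop:transfer}
Suppose that an $N$-probe algorithm has conflict probability $\rho$, where
$8dN^2\rho\le1$. Then every $d$-regular graph $H$ of girth at least $4N$ is
correspondence $q$-colorable.
\end{proposition}
\begin{proof}
For an edge $e=uv$, let $Q_e\eqdf Q_u\cup Q_v$, and let $F_e$ be the event that
the two outputs violate $e$. Then $\Pr[F_e]=\rho$. Whether a run reads exactly a
given set and outputs a given color is determined by the labels in that set.
Hence $(Q_e,F_e)$ is a test of size $2N$.

Fix a vertex $z$. If $z\in Q_e$, then both ends of $e$ are within distance $N$ of
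$z$, and both runs stay within distance $2N-1$ of $z$. Thus the load of $z$ can
be computed in $T_d$ with identity matchings. In particular, all vertices have
the same load. The sum of the loads is at most
$|E(H)|\cdot2N\rho=|V(H)|\cdot dN\rho$. Therefore,
\begin{equation}\label{eq:load}
\sum_e\Pr[F_e\text{ and }z\in Q_e]\le dN\rho\qquad\text{for every }z.
\end{equation}
Since $dN\rho\le1/(8N)$, Lemma~\ref{lemma:tests} provides labels for which no
edge is violated.
\end{proof}

\section{Proof of Main Results}\label{sec:proofs}

\subsection{Exact Messages on the Computation Tree}\label{subsec:exact}
Let $\calT$ denote the infinite rooted tree in which every vertex has $d-1$
children, and let $\calT_u$ denote the subtree rooted at $u$. Deleting an edge of
$T_d$ leaves two copies of $\calT$. A \emph{field} is an assignment of a message
to every vertex of $\calT$. One should think of this message as being sent to the
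parent.

\begin{lemma}\label{lemma:field}
There is a random field $m$, defined jointly with the independent labels, with
the following properties.
\begin{enumerate}
\item Every $m_u$ is uniform, and
$m_u=\Psi(\omega_u;(m_w)_{w\text{ child of }u})$.
\item The labels and messages on disjoint subtrees
$\calT_{u_1},\dots,\calT_{u_i}$ are independent copies of those on $\calT$, and
are independent of the labels outside these subtrees.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply $\Psi$ to a random label and $d-1$ independent uniform messages. The time
of the result exceeds $t$ with probability $a(t)D(t)=1-t$. By symmetry, its color
is uniform given its time. Thus the result is a uniform message.

For $h\ge0$, place independent uniform messages at depth $h$ and independent
labels at the smaller depths, and apply $\Psi$ upwards. By the previous
paragraph, these distributions are consistent as $h$ grows. Kolmogorov's
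extension theorem yields $m$. Both properties hold up to every finite depth by
construction, and hence they hold for $m$.
\end{proof}

We call $m$ the \emph{exact field}. Almost surely, for every $u$, the value
$\theta_u$ and the times of the messages of the children of $u$ are distinct.

Let $v$ be a vertex of $T_d$, and put independent exact fields on the $d$
components of $T_d-v$. The \emph{ideal color} of $v$ is the color of
$\Psi(\omega_v;(m_w)_{w\text{ neighbor of }v})$. For an edge $uv$, independent
exact fields on the two components of $T_d-uv$ define the ideal colors of $u$ and
$v$ simultaneously.

\begin{lemma}\label{lemma:proper}
The ideal colors of the two ends of an edge are almost surely different.
\end{lemma}
\begin{proof}
Let $m_u=(\tau_u,c_u)$ and $m_v=(\tau_v,c_v)$ be the messages at the roots of the
two components, where without loss of generality $\tau_u<\tau_v$. The ideal color
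of each end is obtained by adding the message of the other end to its inputs.

The message $m_v$ arrives after time $\tau_u$, so the ideal color of $u$ is
$c_u$. Adding $m_u$ to the inputs of $v$ changes nothing before time $\tau_u$.
Since $\tau_v>\tau_u$, the new time of $v$ is at least $\tau_u$, and by this time
its inputs show $c_u$. The $d$ inputs of $v$ almost surely have distinct times.
Hence $v$ takes a color that is not shown.
\end{proof}

\subsection{Forcing Chains}
We now trace a message back to the vertex whose wake-up caused it.

\begin{definition}[chain]\label{def:chain}
Consider the labels on $\calT$ and an arbitrary field $n$.
\begin{itemize}
\item A vertex $u$ \emph{starts} the color $c$ if the messages of its children
show at most $q-2$ colors by time $\theta_u$, and $c$ is the first color in
$\sigma_u$ that is not among them.
\item Let $w$ be a child of $u$, and let $b\ne c$. The pair $(u,w)$
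\emph{turns $b$ into $c$ at time $t$} if $\theta_u>t$ and the messages of the
children of $u$ \emph{other than $w$} show exactly the colors
$[q]\setminus\{b,c\}$ by time $t$.
\item A \emph{candidate} of length $\ell\ge0$ from $u$ is a descending path
$u=u_0,\dots,u_\ell$ with colors $c_0,\dots,c_\ell$ such that $c_i\neq c_{i+1}$.
Its \emph{time} is $\theta_{u_\ell}$, and its \emph{value} is the message
$(\theta_{u_\ell},c_0)$.
\item The candidate is a \emph{chain} in $n$ if $u_\ell$ starts $c_\ell$, and
$(u_i,u_{i+1})$ turns $c_{i+1}$ into $c_i$ at time $\theta_{u_\ell}$ for every
$i<\ell$.
\end{itemize}
\end{definition}

Note that the definition of a chain does not refer to the messages of the
vertices on its path. Let $\kappa\eqdf(d-1)(q-1)$. The number of candidates of
length $\ell$ from $u$ is $q\kappa^\ell$. Define
\[
\lambda(t)\eqdf-a(t)D'(t)=1-\frac{D(t)+(1-t)D'(t)}{D(t)},
\qquad \lambda\eqdf\max_{t\in[0,1]}\lambda(t).
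\]
Since $(d,q)$ is subcritical, $\lambda<1$.

\begin{lemma}\label{lemma:chains}
The following hold in the exact field.
\begin{enumerate}
\item A given pair $(u,w)$ turns $b$ into $c$ at time $t$ with probability
$\lambda(t)/\kappa$.
\item Every chain from $u$ has value $m_u$.
\item With probability at least $1-\lambda^L$, there is a chain from $u$ of
length less than $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1)~Let $s(t)$ be the probability that $d-2$ independent uniform messages show
exactly a given set of $q-2$ colors by time $t$. We compute the density of the
forcing time of $d-1$ such messages at $t$. Choose the message that arrives at
time $t$, its color $b$, and the color $c$ that remains. This gives
$-D'(t)=(d-1)\cdot q(q-1)\cdot\frac1q\cdot s(t)=\kappa s(t)$. The required
probability is $a(t)s(t)=\lambda(t)/\kappa$.

(2)~Let $t$ be the time of the chain. By Definition~\ref{def:rule},
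$m_{u_\ell}=(t,c_\ell)$. Suppose that $m_{u_{i+1}}=(t,c_{i+1})$. Before time $t$
the children of $u_i$ show at most $q-2$ colors, and by time $t$ they show
exactly the colors other than $c_i$. Since $\theta_{u_i}>t$, we get
$m_{u_i}=(t,c_i)$. The claim follows by induction.

(3)~Let $m_u=(t,c)$. If $u$ does not start $c$, then $t$ is the forcing time of
its children. In this case, almost surely, $t<\theta_u$ and exactly one child $w$
has a message of time $t$, say $(t,b)$. Then $(u,w)$ turns $b$ into $c$ at time
$t$, and we repeat the argument at $w$.

This descent either produces a chain of length less than $L$, or a candidate of
length $L$ with the following property: $m_{u_L}$ has color $c_L$, and all $L$
turns hold at the time of $m_{u_L}$. For a fixed candidate, the message $m_{u_L}$
and the data that determine the $L$ turns are independent by
Lemma~\ref{lemma:field}. By Part~(1), the property has probability at most
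$\frac1q(\lambda/\kappa)^L$. Now sum over the $q\kappa^L$ candidates.
\end{proof}

\subsection{Successive Refinement}
An \emph{estimator} is a field $n$ in which every $n_u$ is obtained by applying
one fixed measurable function to the labels in a bounded number of top levels of
$\calT_u$. We require this function to be almost surely invariant under the
automorphisms of $\calT_u$, and to commute with the permutations of $[q]$. We say
that $n$ \emph{errs at $u$ by time $t$} if $n_u\ne m_u$ and at least one of these
two messages has time at most $t$. Denote the probability of this event by
$\varepsilon_n(t)$. The function $\varepsilon_n$ is nondecreasing, and
$\varepsilon_n(1)=\Pr[n_u\ne m_u]$.

\begin{definition}[refinement]
Let $n$ be an estimator. The estimator $\Phi_L(n)$ assigns to $u$ the value of
the earliest chain in $n$ from $u$ of length less than $L$. If there is no such
chain, it assigns the blank message.
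\end{definition}

The path of a chain determines its colors, so the earliest chain is almost surely
unique. We fix the following constants, which depend only on $d$ and $q$:
\[
\eta\eqdf\frac{1-\lambda}{4d\kappa},\qquad
\mu\eqdf\lambda+2d\kappa\eta=\frac{1+\lambda}{2},\qquad
K\eqdf\frac{f_{\max}\,q\kappa d}{\mu(1-\mu)^2},\qquad
\delta\eqdf\eta e^{-K}.
\]

\begin{lemma}\label{lemma:error}
Let $n$ be an estimator with $\varepsilon_n(T)\le\eta$, where $T\le 1$. Then for
every $t\le T$,
\[
\varepsilon_{\Phi_L(n)}(t)\le\lambda^L+K\int_0^t\varepsilon_n(s)\,ds .
\]
\end{lemma}
\begin{proof}
Call a candidate \emph{disputed} if it is a chain in exactly one of the fields
$m$ and $n$. Suppose that $m$ has a chain from $u$ of length less than $L$, and
that no candidate from $u$ of time at most $t$ is disputed. By
Lemma~\ref{lemma:chains}(2), every chain in $n$ from $u$ of time at most $t$ then
has value $m_u$. Moreover, if $m_u$ has time at most $t$, then there is such a
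chain of length less than $L$. Thus $\Phi_L(n)$ does not err at $u$ by time $t$.
By Lemma~\ref{lemma:chains}(3), it remains to bound the expected number of
disputed candidates of time at most $t$.

Fix a candidate of length $\ell$, and condition on $\theta_{u_\ell}=s\le t$. Being
a chain consists of $\ell+1$ conditions, one at each $u_i$. In both fields, the
condition at $u_i$ is determined by $\omega_{u_i}$ and by the subtrees of the
children of $u_i$ that are not on the path. By Lemma~\ref{lemma:field}, these
$\ell+1$ blocks of data are independent.

A condition can hold in one field and fail in the other only if $n$ errs by time
$s$ at one of these children. This has probability at most $d\,\varepsilon_n(s)$.
Consequently, for $i<\ell$, the condition at $u_i$ holds in at least one of the
fields with probability at most $\lambda/\kappa+d\eta\le\mu/\kappa<1$.

If the candidate is disputed, then every condition holds in at least one field,
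and some condition holds in exactly one. The probability of this is at most
$(\ell+1)\,d\,\varepsilon_n(s)\,(\mu/\kappa)^{\ell-1}$. Integrating over $s$ and
summing over the candidates, we obtain the bound
\[
\sum_{\ell\ge0}q\kappa^\ell(\ell+1)\,d\,\Big(\frac\mu\kappa\Big)^{\ell-1}
\int_0^tf_{\max}\,\varepsilon_n(s)\,ds=K\int_0^t\varepsilon_n(s)\,ds. \qedhere
\]
\end{proof}

\begin{corollary}\label{coro:iterate}
Suppose that $\varepsilon_n(T)\le\delta$ and $\lambda^L\le\delta$. Then for every
$j\ge0$,
\[
\varepsilon_{\Phi_L^j(n)}(T)\le
\min\Big\{\eta,\ e^K\lambda^L+\frac{K^j}{j!}\Big\}.
\]
\end{corollary}
\begin{proof}
It suffices to prove that for every $t\le T$,
\[
\varepsilon_{\Phi_L^j(n)}(t)\le
\lambda^L\sum_{i<j}\frac{(Kt)^i}{i!}+\delta\,\frac{(Kt)^j}{j!}.
\]
This holds for $j=0$. The right hand side is at most $\delta e^K=\eta$. Hence
Lemma~\ref{lemma:error} applies, and it turns the bound for $j$ into the bound
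for $j+1$.
\end{proof}

The iteration needs a reasonably accurate estimator to start from. We obtain one
by advancing in time in small steps.

\begin{lemma}\label{lemma:start}
There is an estimator $n^*$ such that $\varepsilon_{n^*}(1)\le\delta$.
\end{lemma}
\begin{proof}
Call $T\in[0,1]$ \emph{reachable} if some estimator $n$ has
$\varepsilon_n(T)\le\delta$. Clearly $0$ is reachable. Let $T$ be reachable. By
Corollary~\ref{coro:iterate} with large $L$ and $j$, some estimator $n$ has
$\varepsilon_n(T)\le\delta/2$. Replace all messages of $n$ of time greater than
$T$ by blanks, and let $T'\eqdf\min\{1,T+\delta/2\}$. The new estimator errs at
$u$ by time $T'$ only if $n$ errs at $u$ by time $T$, or the time of $m_u$ lies
in $(T,T']$. Hence $T'$ is reachable. After finitely many steps we reach $1$.
\end{proof}

\subsection{The Cost of a Refinement}
The \emph{cost} of a procedure that computes $n_u$ is the number of labels that
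it reads, counted with repetitions. For every procedure below, the cost is a
bounded function of the labels in $\calT_u$, and is at least $1$.

\begin{lemma}\label{lemma:cost}
For every integer $r\ge1$ there is a constant $A=A(d,q,r)\ge2$ with the following
property. Let $n$ be an estimator with $\varepsilon_n(1)\le\eta$ that is computed
at cost $V$. Then, for every $L\ge1$, the estimator $\Phi_L(n)$ can be computed
at a cost $V'$ such that $\|V'\|_r\le A\|V\|_r$.
\end{lemma}
\begin{proof}
Partition $(0,1]$ into $\lceil1/\eta\rceil$ intervals $I=(s,s']$ of length at
most $\eta$. For each interval, define the following procedure.

\medskip
\noindent $\search_I(u,c,h)$:
\begin{enumerate}
\item If $h=0$, return.
\item Read the labels of $u$ and of its children. Compute $n_w$ for every child
$w$ of $u$.
\item For every child $w$ and color $b\ne c$ such that, in the field $n$, the
pair $(u,w)$ turns $b$ into $c$ at some time in $I$, call $\search_I(w,b,h-1)$.
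\end{enumerate}

We call $\search_I(u,c,L)$ for every $I$ and $c$. Line~2 is then executed at all
the vertices of every chain from $u$ of length less than $L$. The information
collected in Line~2 decides which candidates through these vertices are chains.
Hence it determines the message of $\Phi_L(n)$ at $u$.

Fix $I=(s,s']$, and let $X_h(u,c)$ denote the cost of $\search_I(u,c,h)$. Let $Y$
be the cost of Line~2, and let $y\eqdf\|Y\|_r$. Then $1\le y\le2d\|V\|_r$. Let
$J_{w,b}$ be the indicator of the condition in Line~3. For $h\ge1$,
\[
X_h(u,c)=Y+\sum_wZ_w,\qquad Z_w\eqdf\sum_{b\ne c}J_{w,b}\,X_{h-1}(w,b).
\]
We use three properties of the indicators.
\begin{itemize}
\item[(i)] $J_{w,b}$ is independent of the labels in $\calT_w$.
\item[(ii)] For each $w$, at most one $b$ has $J_{w,b}=1$. Indeed, the set of
colors shown by the other children grows with time, so it equals at most one set
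of size $q-2$.
\item[(iii)] $\E J_{w,b}\le\lambda/\kappa+2d\eta=\mu/\kappa$. Indeed, suppose
that $J_{w,b}=1$, that $n$ equals $m$ at the other children, and that none of
their times lies in $I$. Then $(u,w)$ turns $b$ into $c$ at time $s$ in the exact
field.
\end{itemize}

Let $\nu_i$ denote the maximum of $\|X_h(u,c)\|_i$ over all $c$ and all $h\le L$.
This maximum is finite. Set $\nu_0\eqdf0$ and $C_0\eqdf0$. We prove by induction
on $i\le r$ that $\nu_i\le C_iy$, where $C_i$ depends only on $d$, $q$ and $i$.

Expand $(Y+\sum_wZ_w)^i$ into $d^i$ monomials. By (i)--(iii), the monomials
$Z_w^i$ have total expectation at most
$\kappa\cdot(\mu/\kappa)\,\nu_i^i=\mu\nu_i^i$. In particular,
$\|Z_w\|_i\le\nu_i$. By H\"older's inequality, a monomial that contains $Y$ has
expectation at most $y\max\{y,\nu_i\}^{i-1}$. Every other monomial is a product
of powers of distinct variables $Z_w$, with exponents at most $i-1$. We have
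$Z_w\le\sum_bX_{h-1}(w,b)$, and these upper bounds are independent for distinct
$w$. Hence such a monomial has expectation at most $(q\nu_{i-1})^i$. Taking the
maximum over $c$ and $h$, we get
\[
(1-\mu)\,\nu_i^i\le d^i\Big(y\max\{y,\nu_i\}^{i-1}+(qC_{i-1}y)^i\Big).
\]
If $\nu_i\ge y$, divide by $\nu_i^{i-1}$ to obtain $\nu_i\le C_iy$, where
$C_i\eqdf d^i\big(1+(qC_{i-1})^i\big)/(1-\mu)$. If $\nu_i<y$, the same bound is
trivial. This completes the induction.

Summing over $I$ and $c$ gives
$\|V'\|_r\le q\lceil1/\eta\rceil\,C_r\cdot2d\,\|V\|_r$, as required.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:probe} and~\ref{thm:main}}\label{subsec:final}

\begin{proposition}\label{prop:ideal}
For every integer $k\ge1$ and every sufficiently large $N$, there is an $N$-probe
algorithm whose output at $v$ differs from the ideal color of $v$ with
probability at most $N^{-k}$.
\end{proposition}
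\begin{proof}
Let $r\eqdf2k+2$, and let $A$ be the constant of Lemma~\ref{lemma:cost}. Set
\[
j\eqdf\Big\lfloor\frac{\log N}{2\log A}\Big\rfloor,\qquad L\eqdf j^2,\qquad
n\eqdf\Phi_L^j(n^*),
\]
where $n^*$ is the estimator of Lemma~\ref{lemma:start}. It does not depend on
$N$, and is computed at constant cost by reading a fixed number of levels. For
large $N$ we have $\lambda^L\le\delta$. By Corollary~\ref{coro:iterate}, all the
intermediate estimators have error at most $\eta$, so Lemma~\ref{lemma:cost}
applies to each of the $j$ refinements.

The algorithm reads $v$ and its neighbors. For every neighbor $w$, it computes
$n_w$ in the component of $T_d-v$ rooted at $w$. It then outputs the color of
$\Psi(\omega_v;(n_w)_w)$. If the cost is about to exceed $N$, it stops and outputs
the first color in $\sigma_v$. Loops over vertices are executed in increasing
order of $\theta$, loops over colors in the order $\sigma_v$, and loops over
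intervals from left to right. With these conventions the algorithm satisfies
Definition~\ref{def:probe}.

Let $W$ be the cost of the algorithm without the early stop. Then
$\|W\|_r=O(A^j)=O(\sqrt N)$. By Markov's inequality,
$\Pr[W>N]=O(N^{-r/2})=O(N^{-k-1})$. If $W\le N$, then the output is the ideal
color unless $n_w\ne m_w$ for some neighbor $w$. By
Corollary~\ref{coro:iterate}, the latter event has probability at most
\[
d\,\Big(e^K\lambda^{j^2}+\frac{K^j}{j!}\Big).
\]
Since $j=\Theta(\log N)$, this decays faster than every power of $1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:probe}]
Use the algorithm of Proposition~\ref{prop:ideal}. By Lemma~\ref{lemma:proper},
almost surely, two adjacent vertices output the same color only if one of them
misses its ideal color.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:probe} with $k=3$ and a sufficiently large $N\ge16d$. The
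conflict probability $\rho$ satisfies $8dN^2\rho\le16d/N\le1$. Let $g\eqdf4N$.
Given a graph $G$ as in the theorem and a $q$-correspondence on it, embed $G$ in
a $d$-regular graph $H$ by Proposition~\ref{prop:regular}. Extend the
correspondence to $H$ arbitrarily, and apply Proposition~\ref{prop:transfer}.
\end{proof}

\begin{thebibliography}{ALM02}

\bibitem[AB05]{AB05}
D.~Aldous and A.~Bandyopadhyay.
A survey of max-type recursive distributional equations.
\emph{Ann. Appl. Probab.} 15, 2005.

\bibitem[ALM02]{ALM02}
A.~Amit, N.~Linial, and J.~Matou\v{s}ek.
Random lifts of graphs: independence and chromatic number.
\emph{Random Structures Algorithms} 20, 2002.

\bibitem[AM97]{AM97}
D.~Achlioptas and M.~Molloy.
The analysis of a list-coloring algorithm on a random graph.
In \emph{Proc. FOCS}, 1997.

\bibitem[AM03]{AM03}
D.~Achlioptas and C.~Moore.
Almost all graphs with average degree 4 are 3-colorable.
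\emph{J. Comput. System Sci.} 67, 2003.

\bibitem[AS16]{AS16}
N.~Alon and J.~Spencer.
\emph{The Probabilistic Method}. Wiley, fourth edition, 2016.

\bibitem[Ber23]{Ber23}
A.~Bernshteyn.
Distributed algorithms, the Lov\'asz Local Lemma, and descriptive combinatorics.
\emph{Invent. Math.} 233, 2023.

\bibitem[BK77]{BK77}
O.~V. Borodin and A.~V. Kostochka.
On an upper bound of a graph's chromatic number, depending on the graph's degree
and density.
\emph{J. Combin. Theory Ser. B} 23, 1977.

\bibitem[Cat78]{Cat78}
P.~A. Catlin.
A bound on the chromatic number of a graph.
\emph{Discrete Math.} 22, 1978.

\bibitem[Chv70]{Chv70}
V.~Chv\'atal.
The smallest triangle-free 4-chromatic 4-regular graph.
\emph{J. Combin. Theory} 9, 1970.

\bibitem[CP19]{CP19}
Y.-J. Chang and S.~Pettie.
A time hierarchy theorem for the LOCAL model.
\emph{SIAM J. Comput.} 48, 2019.

\bibitem[DP18]{DP18}
Z.~Dvo\v{r}\'ak and L.~Postle.
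Correspondence coloring and its application to list-coloring planar graphs
without cycles of lengths 4 to 8.
\emph{J. Combin. Theory Ser. B} 129, 2018.

\bibitem[EH13]{EH13}
G.~Even and N.~Halabi.
Analysis of the min-sum algorithm for packing and covering problems via linear
programming.
arXiv:1302.3518, 2013.

\bibitem[EL75]{EL75}
P.~Erd\H{o}s and L.~Lov\'asz.
Problems and results on 3-chromatic hypergraphs and some related questions.
In \emph{Infinite and Finite Sets}, North-Holland, 1975.

\bibitem[FT10]{FT12}
B.~Farzad and D.~O. Theis.
Random lifts of $K_5\setminus e$ are 3-colourable.
arXiv:1003.1527, 2010.

\bibitem[Gr\"u70]{Gru70}
B.~Gr\"unbaum.
A problem in graph coloring.
\emph{Amer. Math. Monthly} 77, 1970.

\bibitem[HW18]{HW18}
C.~Hoppen and N.~Wormald.
Local algorithms, regular graphs of large girth, and random regular graphs.
\emph{Combinatorica} 38, 2018.

\bibitem[JT95]{JT95}
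T.~R. Jensen and B.~Toft.
\emph{Graph Coloring Problems}. Wiley, 1995.

\bibitem[Kim95]{Kim95}
J.~H. Kim.
On Brooks' theorem for sparse graphs.
\emph{Combin. Probab. Comput.} 4, 1995.

\bibitem[Kos78]{Kos78}
A.~V. Kostochka.
Degree, girth and chromatic number.
In \emph{Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18,
1978.

\bibitem[Law78]{Law78}
J.~Lawrence.
Covering the vertex set of a graph with subgraphs of smaller degree.
\emph{Discrete Math.} 21, 1978.

\bibitem[NO08]{NO08}
H.~N. Nguyen and K.~Onak.
Constant-time approximation algorithms via local improvements.
In \emph{Proc. FOCS}, 2008.

\bibitem[NP21]{NP21}
JD~Nir and X.~P\'erez-Gim\'enez.
The chromatic number of random lifts of complete graphs.
arXiv:2109.13347, 2021.

\bibitem[RS20]{RS20}
W.~Rosenbaum and J.~Suomela.
Seeing far vs.\ seeing wide: volume complexity of local graph problems.
In \emph{Proc. PODC}, 2020.

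\bibitem[SW07a]{SW07a}
L.~Shi and N.~Wormald.
Colouring random 4-regular graphs.
\emph{Combin. Probab. Comput.} 16, 2007.

\bibitem[SW07b]{SW07b}
L.~Shi and N.~Wormald.
Colouring random regular graphs.
\emph{Combin. Probab. Comput.} 16, 2007.

\end{thebibliography}

\appendix

\section{On Isolated Short Cycles and Random Lifts}\label{app:cycles}

In a \emph{random $M$-lift} of a fixed graph, the matchings that replace the
edges are uniform and independent. Such a lift may contain a few short cycles, so
Theorem~\ref{thm:main} does not apply to it directly. We extend the theorem as
follows.

\begin{theorem}\label{thm:cycles}
Let $(d,q)$ be subcritical. There is a constant $g$ with the following property.
If $G$ has maximum degree at most $d$, and every two distinct cycles of length
less than $g$ are at distance at least $g$, then $G$ is correspondence
$q$-colorable.
\end{theorem}
\begin{proof}
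Use the algorithm of Proposition~\ref{prop:ideal} with $k=7$ and a large $N$, and
let $g\eqdf4N$. The constants in the $O(\cdot)$ notation depend only on $d$ and
$q$.

Delete one edge from every cycle of length less than $g$. Call the two ends of a
deleted edge \emph{pinned}, and prescribe for them colors that do not violate
this edge. The remaining graph has girth at least $g$. Embed it in a $d$-regular
graph $H$ by Proposition~\ref{prop:regular}, and extend the correspondence. In
$H$, pinned vertices are not adjacent, and pinned vertices of different cycles
are at distance at least $g$. Thus a ball of radius $2N-1$ contains at most two
pinned vertices. It suffices to color $H$ so that every pinned vertex gets its
prescribed color.

Condition the label of every pinned vertex $u$ on the event that
$\theta_u<N^{-2}$ and that $\sigma_u$ begins with the prescribed color. The labels
remain independent. Since $p_0=p_1=1$, we have $D'(0)=0$, and $a'(0)=-1$
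by~\eqref{eq:a}. Hence, for large $N$, each of these events has probability at
least $N^{-2}/(2q)$. It follows that the conditioning multiplies the probability
of an event that is determined in a ball of radius $2N-1$ by at most $4q^2N^4$.
By~\eqref{eq:load}, the edge tests of Proposition~\ref{prop:transfer} now put on
each vertex a load of at most
\[
4q^2N^4\cdot dN\cdot2N^{-7}=O(N^{-2}).
\]

For every pinned vertex $u$, add a test with the set $Q_u$ that fails if the
output at $u$ is not the prescribed color. To bound its failure probability,
identify the ball of radius $2N-1$ around $u$ with a ball of $T_d$. Put exact
fields on the components of $T_d-u$. Then condition on the above events for $u$
and for the other pinned vertex $v$ in the ball, if there is one. The output
differs from the ideal color with conditional probability at most
$4q^2N^4\cdot N^{-7}$.

The ideal color of $u$ is the prescribed one unless the message of some neighbor
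$w$ of $u$ has time less than $N^{-2}$. In that case, either $\theta_w<N^{-2}$,
or at least $q-1\ge2$ children of $w$ have messages of time less than $N^{-2}$.
The vertex $w$ is not pinned, and at most one child of $w$ has $v$ in its
subtree. By Lemma~\ref{lemma:field}, the conditioning affects neither $\theta_w$
nor the messages of the other children. Hence this case has probability
$O(N^{-2})$.

Each new test therefore fails with probability $O(N^{-2})$, and every vertex can
be read by at most two of them. In total, all tests have size $2N$ and every load
is $O(N^{-2})$. For large $N$ this is at most $1/(8N)$, and
Lemma~\ref{lemma:tests} completes the proof.
\end{proof}

\begin{corollary}\label{coro:K5}
Let $G$ be a fixed graph of maximum degree at most $4$. A random $M$-lift of $G$
is $3$-colorable with probability tending to one as $M\to\infty$. For $G=K_5$,
its chromatic number equals $3$ with probability tending to one.
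\end{corollary}
\begin{proof}
Let $g$ be the constant of Theorem~\ref{thm:cycles} for the pair $(4,3)$. Two
distinct cycles of length less than $g$ at distance less than $g$ yield a
subgraph with at most $3g$ vertices and more edges than vertices. Any given $e$
edges are present in the lift with probability at most $(M-e)^{-e}$. Hence the
expected number of such subgraphs is $O(1/M)$, and Theorem~\ref{thm:cycles}
applies with probability $1-O(1/M)$.

For the lower bound, consider the lift of one triangle of $K_5$. Its cycles have
lengths $3\ell$, where $\ell$ ranges over the cycle lengths of a uniform
permutation of $M$ elements. The probability that all these lengths are even is
$0$ for odd $M$, and is $2^{-M}\binom{M}{M/2}=o(1)$ for even $M$. Thus the lift
contains an odd cycle with probability tending to one.
\end{proof}

\end{document}
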